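\documentclass[11pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb}

\title{An asymptotic existence theorem for arbitrary singularities\\ at general points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\OO}{\mathcal O}
\newcommand{\II}{\mathcal I}
\newcommand{\FF}{\mathcal F}
\newcommand{\mm}{\mathfrak m}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\fl}{\longrightarrow}
\newcommand{\proof}{\noindent\textsc{Proof: }}
\newcommand{\sq}{\hfill$\square$\medskip}

\begin{document}
\maketitle

\section*{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n\geq 2$, and $L$ an ample divisor. Let $S_1,\ldots,S_r$ $(r\geq1)$ be analytic types of isolated hypersurface singularities. When $n=2$, topological types are allowed as well. Write $\tau(S)$ for the number of conditions imposed by $S$: it is the Tjurina number for an analytic type, and the codimension $\tau^{es}$ of the equisingular stratum for a topological type.

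Given distinct points $P_1,\ldots,P_r$ of $X$, denote by $E$ the family of divisors in $|dL|$ having a singularity of type $S_i$ at $P_i$ for every $i$. Its expected dimension is
$$e_0=\dim|dL|-\sum_{i=1}^r\bigl(\tau(S_i)+n\bigr).$$
We call $E$ \emph{regular} at a divisor $D$ if the scheme $E$ is smooth of dimension $e_0$ at $D$. This requires $e_0\geq0$. We prove that this necessary condition is very nearly sufficient.

\begin{theorem}\label{main}
Given $X$, $L$ and an integer $\mu$, there is a constant $C$ with the following property. Suppose that the $S_i$ have Milnor numbers at most $\mu$, that
$$\sum_{i=1}^r\bigl(\tau(S_i)+n\bigr)\leq\dim|dL|-Cd^{\,n-2},$$
and that $(P_1,\ldots,P_r)$ is general in $X^r$. Then $|dL|$ contains an irreducible divisor which has type $S_i$ at each $P_i$, has no other singular point, and at which $E$ is regular.
\end{theorem}

On a surface the error term does not depend on $d$. In the plane, for instance, any singularities of bounded Milnor number can be imposed at general points as soon as
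$$\sum\bigl(\tau(S_i)+2\bigr)\leq\frac{d(d+3)}2-C.$$
So the parameter count decides the regular existence problem at general points, except for finitely many values of $e_0$.

For ordinary multiple points of plane curves, $E$ is open in a linear system. Its dimension is given, for large $d$, by the theorem of Alexander and Hirschowitz \cite{AH}, and Mignon \cite{Mi} showed that its general member has exactly the prescribed singularities whenever $e_0\geq0$. Theorem~\ref{main} is a nonlinear counterpart of these two results.

The general existence theorems for other singularities are due to Greuel, Lossen and Shustin \cite{GLS1}, Keilen and Tyomkin \cite{KT}, and Shustin \cite{Sh2}; see the survey \cite{GS}. In the plane, \cite{Sh2} allows a total Milnor number of about $d^2/9$. These works replace each singularity by a zero-dimensional scheme, so that the problem becomes linear. This step already wastes a fixed proportion of the parameters, even when the schemes are known to have maximal rank, as in Ro\'e's work \cite{Ro}. A cusp then costs $5$ conditions instead of $4$, and an $A_k$ point about $3k/2$ instead of $k+2$. Patchworking \cite{Sh1,SW} avoids this waste for special classes, such as simple singularities, but is used there to construct singular points whose position is not prescribed.

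Two limitations should be stated. We do not know whether $C$ can be replaced by $0$ for large $d$, so the isolated curves of \cite{Mi} are not recovered. Also, we give no useful estimate of $C$ in terms of $\mu$, and hence nothing on the sharp degree bound conjectured by Hirschowitz.

\medskip
\noindent\emph{\textbf{Strategy of the proof}}

We degenerate $|dL|$ to a space of polynomials $\sum a_k(x)y^k$, where $x$ is a single variable and $k\in\Z^{n-1}$. The $a_k$ are called the \emph{rows}. The use of monomial degenerations in interpolation is well established; see \cite{Du}, and the recent work on Nagata's conjecture \cite{OAI,It}.

We then give the rows very different sizes. The main observation is that, at suitable points, an arbitrary singularity degenerates to a condition of a very simple form. If it imposes $c$ conditions, then $c-1$ of them become vanishing conditions on individual rows, and the last one becomes a binomial equation. No normal form is needed: the reason is that the tangent spaces to a singularity class are ideals.

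The vanishing conditions are handled by Hermite interpolation in one variable. The binomial equation may be charged to any one of the rows occurring in it. This freedom plays the part of the differential Horace lemma of \cite{AH}, and lets us fill almost all the rows exactly. The limit solution is transversal, so it deforms, as in patchworking.

Finally, the construction gives a second vanishing statement, for the family in which the points are allowed to move. It excludes further singularities even when $e_0$ is small.

\medskip
\noindent\emph{\textbf{Contents}}

Section 1 fixes the definitions. Section 2 describes the limit of one singularity. Section 3 reduces the problem for a space of monomials to a combinatorial one, which is solved in section 4. Theorem~\ref{main} is proved in section 5.

\section{Local conditions}

Fix an integer $K\geq2$. Let $\OO$ be the ring of holomorphic germs at a point of $\C^n$, with maximal ideal $\mm$, and put $J=\OO/\mm^K$. The contact group, generated by coordinate changes and multiplications by units, acts on $J$. The Jacobian ideal of a germ $f$ is denoted by $j(f)$.

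\begin{definition}
A \emph{local condition} of order $K$ is a smooth, irreducible, locally closed subvariety $\Sigma\subset\mm/\mm^K$, invariant under the contact group, whose tangent spaces are ideals of $J$ containing $\mm^{K-1}/\mm^K$. Its codimension in $J$ is denoted by $c(\Sigma)$.
\end{definition}

By invariance, it makes sense to say that a section $f$ of a line bundle \emph{satisfies} $\Sigma$ at a point $P$. In that case let $I_P(f)\subset\OO_P$ be the inverse image of the tangent space to $\Sigma$ at the jet of $f$, and put
$$I_P^+(f)=I_P(f)+j(f).$$
Invariance also gives $(f)+\mm\,j(f)\subset I_P(f)$. Hence $I_P^+(f)$ is spanned over $\C$ by $I_P(f)$ and the $n$ partial derivatives. Both ideals depend only on the class of $f$ in $J$.

\medskip
\noindent\textbf{Examples.} Let $S$ have Milnor number at most $\mu$, and take $K=\mu+2$. A germ of type $S$ is $(\mu+1)$-determined, and $\mm^{\mu+1}\subset\mm\,j(f)$.

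$1^\circ$) The jets of analytic type $S$ form an orbit of the contact group. Its tangent ideal is $(f)+\mm\,j(f)$, of colength $\tau(S)+n$ (\cite{GLS2}, I.2).

$2^\circ$) For $n=2$, the jets of topological type $S$ form a smooth locally closed subvariety. Its tangent space is the ideal of equisingular deformations with fixed singular point, of colength $\tau^{es}(S)+2$ (\cite{Wa}; \cite{GLS2}, II.2; \cite{GLS3}, 1.1). We take any irreducible component.

In both cases we obtain a local condition with $c(\Sigma)=\tau(S)+n$.

\begin{definition}
Let $\Sigma_1,\ldots,\Sigma_r$ be local conditions, and $V'\subset V$ two finite dimensional spaces of sections of a line bundle. A \emph{solution} in $(V,V')$ consists of $f\in V$ and distinct points $P_i$ such that $f$ satisfies $\Sigma_i$ at $P_i$, and both maps
$$V\fl\bigoplus_i\OO_{P_i}/I_{P_i}(f),\qquad V'\fl\bigoplus_i\OO_{P_i}/I^+_{P_i}(f)$$
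are surjective.
\end{definition}

The first surjectivity says that the jet map is transversal to $\prod\Sigma_i$. By the implicit function theorem, a solution therefore survives a small perturbation of a basis of $V$ adapted to $V'$. Indeed both surjectivities are open conditions.

\medskip

From now on $\ell=n-1$. We write $\|\cdot\|$ for the Euclidean norm of a vector, and $|\cdot|$ for the sum of its entries.

\section{The limit of a local condition}

We work at the point $x=0$, $y=(1,\ldots,1)$ of $\C\times\C^\ell$. Put
$$R=\C[x]/(x^K),\qquad\rho=nK,\qquad B=\{k\in\Z^\ell:\|k\|\leq4\rho\}.$$
For a finite set $Q\subset\Z^\ell$, consider the map
$$j_Q:R^Q\fl J,\qquad(a_k)\longmapsto\sum a_k(x)y^k.$$
It is surjective if $Q$ contains a \emph{cube}, that is, a translate of $\{0,\ldots,K-1\}^\ell$.

Fix a local condition $\Sigma$ of codimension $c$. Then $\Sigma_B=j_B^{-1}(\Sigma)$ is a smooth irreducible cone of codimension $c$ in $R^B$. The torus $T=(\C^*)^B$ acts on $R^B$ by scaling the rows. For $1\leq b\leq\ell$, the operator $y_b\,\partial/\partial y_b$ acts by $\vartheta_ba=(k_ba_k)_{k\in B}$. Since $I(f)$ is an ideal containing $\mm\,j(f)$, the variety $\Sigma_B$ and its translates by $T$ have the following property:
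\begin{equation}\label{tangent}
\text{the tangent space at $a$ is an $R$-module containing every $x\,\vartheta_ba$.}
\end{equation}

\subsection{Initial degenerations}

Given $v\in\R^B$, assign the weight $v_k$ to the $K$ coordinates of the row $k$. Let $\mathrm{in}_v$ be the ideal generated by the forms of lowest weight of the equations of $\overline{\Sigma_B}$, and let $Z(v)$ be its zero set. For integral $v$, this is the support of the flat limit, as $t\to0$, of the closure of
$$\Sigma_B(t)=\{a\in R^B:(t^{v_k}a_k)_k\in\Sigma_B\}.$$

We use the following standard facts (\cite{St}, chapters 1 and 2). There is a finite set $\mathcal E\subset\Z^B$ of primitive vectors $e$, with $|e|=0$, such that:
\begin{itemize}
\item[(G1)] $\mathrm{in}_v$ depends only on the signs ($+$, $0$ or $-$) of the numbers $e\cdot v$, $e\in\mathcal E$;
\item[(G2)] $Z(v)$ is invariant under the subgroup of $T$ defined by the characters $e\in\mathcal E$ with $e\cdot v=0$;
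\item[(G3)] $\mathrm{in}_{v+\delta v'}=\mathrm{in}_{v'}(\mathrm{in}_v)$ for small $\delta>0$.
\end{itemize}
For $\mathcal E$ one takes the directions of the differences between the row multidegrees of the monomials in each element of a homogeneous universal Gr\"obner basis. By (G1), any $v$ can be replaced by an integral one. So $Z(v)$ always has pure codimension $c$.

\begin{lemma}\label{branch}
Let $v$ be integral, $Z$ an irreducible component of $Z(v)$, and $a$ a general point of $Z$. There exist an integer $\gamma\geq1$, a neighbourhood $U$ of $a$ in $Z$, a disc $\Delta$ and a holomorphic map $\Phi:U\times\Delta\to R^B$ such that $\Phi(\cdot,0)$ is the inclusion and, for $s\neq0$, $\Phi(\cdot,s)$ is an open embedding into $\Sigma_B(s^\gamma)$. In particular $Z$ has property (\ref{tangent}) at $a$.
\end{lemma}

\proof Let $Y\subset R^B\times\C$ be the closure of the union of the $\Sigma_B(t)\times\{t\}$, $t\neq0$. The subvariety obtained in the same way from $\overline{\Sigma_B}\setminus\Sigma_B$ is proper, and all its components dominate $\C$. So it does not contain the divisor $Z\times\{0\}$ of $Y$.

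Choose a divisor above $Z\times\{0\}$ in the normalization of $Y$. At its general point, the normalization is smooth, the divisor is \'etale over $Z$, and $t=s^\gamma$ for a local equation $s$ of the divisor. This gives $\Phi$. The space $T_aZ$ is then a limit of tangent spaces to the $\Sigma_B(t)$, and (\ref{tangent}) passes to the limit. \sq

\subsection{Walls}

Fix algebraically independent positive real numbers $\lambda_1,\ldots,\lambda_\ell$. For $z\in\R^\ell$ and $\eps>0$, put
$$v_k(z,\eps)=\|k-z\|^2+\eps\lambda^k\qquad(k\in\Z^\ell).$$
We always assume that $\|z\|\leq3\rho$, and that $\eps\lambda^k\leq1$ for $k\in B$. We write $Z(z,\eps)$ for the set $Z(v)$ defined by the restriction of these weights to $B$.

The cube $Q_z=\lfloor z\rfloor+\{0,\ldots,K-1\}^\ell$ lies in $B$, and its weights are at most $\ell K^2+1\leq\rho^2$. Therefore
\begin{equation}\label{far}
v_k(z,\eps)>v_h(z,\eps)\quad\text{if }h\in Q_z\text{ and }\|k-z\|>\rho.
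\end{equation}
This applies in particular to every $k\notin B$.

For $m\in\{0,\ldots,K\}^B$ let $\Lambda_m=\bigoplus x^{m_k}R\subset R^B$. When $m_k<K$, let $[a]_k$ be the coefficient of $x^{m_k}$ in $a_k$. For $e\in\Z^B$ put $\bar e=\sum e_kk\in\Z^\ell$.

\begin{definition}
A \emph{wall} of $\Sigma$ is a triple $(m,e,Z)$ with the following properties.
\begin{itemize}
\item[$i)$] $|m|=c-1$. The vector $e\in\Z^B$ is primitive, $|e|=0$, $\bar e\neq0$, and $m_k<K$ on the support of $e$.
\item[$ii)$] $Z$ is an irreducible hypersurface of $\Lambda_m$ on which $\prod[a]_k^{e_k}$ is a nonzero constant.
\item[$iii)$] For every sufficiently small $\eps>0$, there is a $z$ such that $Z$ is a component of $Z(z,\eps)$.
\end{itemize}
\end{definition}

The model is the node. The curve $a_0(x)+a_1(x)y=0$ is singular at $(0,1)$ when $a_0(0)=a_1(0)=0$ and $a_0'(0)=-a_1'(0)$: two vanishing conditions and one binomial.

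\begin{proposition}\label{walls}
Every local condition has $\ell$ walls whose vectors $\bar e$ are linearly independent.
\end{proposition}

\proof Fix for the moment a small rational $\eps$. For a nonzero $e\in\Z^B$ with $|e|=0$,
$$e\cdot v(z,\eps)=\sum e_k\|k\|^2+\eps\sum e_k\lambda^k-2\,\bar e\cdot z.$$
By the choice of $\lambda$, the constant term of this affine function of $z$ is not zero. So it has no zero if $\bar e=0$, and it defines a hyperplane otherwise. If two vectors define the same hyperplane, the two functions have a rational ratio, since their linear parts are rational. The same remark, applied to a linear combination, then shows that the vectors are proportional.

Consider the hyperplanes coming from $\mathcal E$. Call $z$ \emph{active} if it lies on exactly one of them and $Z(z,\eps)$ is not invariant under $T$.

\medskip
\noindent$\bullet$ \emph{The normals to the hyperplanes containing an active point span $\R^\ell$.}

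We first note that $Z(z,\eps)$ is invariant under translations in any row $k\in B$ with $\|k-z\|>\rho$. To see this, replace the weights by integral weights $v$ with the same signs, still satisfying (\ref{far}) on $B$. Given $g\in R$, choose $g'\in R^{Q_z}$ with the same jet as $gy^k$. Consider the vector with entry $g$ in the row $k$ and entries $-t^{v_k-v_h}g'_h$ in the rows $h\in Q_z$. Translation by it preserves $\Sigma_B(t)$, and it tends to the vector with the single entry $g$.

Suppose now that a unit vector $\omega$ is orthogonal to all the normals in question. For a general $z_0$ close to $0$, the segment $z_0+[-2\rho,2\rho]\,\omega$ misses the hyperplanes parallel to $\omega$, and none of its points lies on two hyperplanes. So it has no active point. Wherever it meets a hyperplane, $Z(z,\eps)$ is invariant under $T$, hence equal to its own initial degenerations. By (G1) and (G3), $Z(z,\eps)$ is constant along the segment. But every $k\in B$ is at distance greater than $\rho$ from one of the two ends. So this nonempty set is invariant under all translations of $R^B$, which contradicts $c\geq1$.

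\medskip
\noindent$\bullet$ \emph{An active point gives a triple satisfying $i)$ and $ii)$.}

Let $e$ define the hyperplane through the active point, and let $Z$ be a component of $Z(z,\eps)$ which is not invariant under $T$. By (G2), it is invariant under the connected subtorus defined by $e$. Let $a$ be general in $Z$, and let $m_k$ be the order of $a_k$ (with $m_k=K$ if $a_k=0$). Then $Z\subset\Lambda_m$, and $Z\neq\Lambda_m$. So $W=T_aZ$ is a proper subspace of $\Lambda_m$.

The space $W$ contains $(\theta_ka_k)_k$ for every $\theta\in\C^B$ with $e\cdot\theta=0$. By lemma \ref{branch} it is an $R$-module, and it contains $x\,\vartheta_ba$, where $b$ is chosen with $\bar e_b\neq0$. Hence $W$ contains $(x\theta_ka_k)_k$ for \emph{every} $\theta\in\C^B$. Thus $W\supset x\Lambda_m$.

The quotient $\Lambda_m/x\Lambda_m$ has coordinates $[\,\cdot\,]_k$, for $m_k<K$. Its proper subspace $W/x\Lambda_m$ contains the vectors $(\theta_k[a]_k)$ with $e\cdot\theta=0$. This forces $m_k<K$ on the support of $e$, and
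\begin{equation}\label{log}
T_aZ=\Bigl\{a'\in\Lambda_m:\ \sum_ke_k\frac{[a']_k}{[a]_k}=0\Bigr\}.
\end{equation}
So $Z$ is a hypersurface of $\Lambda_m$ on which $\prod[a]_k^{e_k}$ is constant, and $c=|m|+1$.

\medskip
\noindent$\bullet$ It remains to obtain $iii)$. For each small rational $\eps$ we have found $\ell$ active points with independent normals. Some $\ell$-tuple of sign vectors occurs for a sequence of values of $\eps$ tending to $0$. The set of pairs $(z,\eps)$ having a given sign vector is convex. So each of these $\ell$ sign vectors occurs for every small real $\eps>0$, and (G1) concludes. \sq

\section{Systems of monomials}

Let $\al:\Z^\ell\to\N$ have finite support, and fix an integer $\kappa\geq K$. For each $k$, let $V_k$ be the span of $\al(k)$ consecutive powers of $x$, and let $V'_k\subset V_k$ be the span of at least $\al(k)-\kappa$ consecutive ones. Put $V=\bigoplus V_ky^k$ and $V'=\bigoplus V'_ky^k$. These are spaces of functions on $(\C^*)^n$.

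Let $\Sigma_1,\ldots,\Sigma_r$ be local conditions. Choose for each $i$ a wall of $\Sigma_i$ and a \emph{level} $s_i\in\Z^\ell$. Translating the two vectors of the wall by $s_i$, we get functions $m^i$ and $e^i$ on $\Z^\ell$, supported in the \emph{window} $s_i+B$. For some of the indices $i$, choose also a \emph{mark} $k_i$ in the support of $e^i$.

\begin{definition}
These choices form a \emph{placement} if, for every row $k$ lying in some window,
\begin{itemize}
\item[{\rm(P1)}] $\sum_im^i_k\leq\al(k)-\kappa$,
\item[{\rm(P2)}] $\sum_im^i_k+\#\{i:k_i=k\}\leq\al(k)-1$,
\end{itemize}
and if moreover
\begin{itemize}
\item[{\rm(P3)}] the vectors $e^i$ of the unmarked indices are linearly independent.
\end{itemize}
\end{definition}

The left side of (P2) is the \emph{load} of the row $k$. The three properties are preserved when indices are deleted.

\begin{proposition}\label{glue}
If a placement exists, there is a solution in $(V,V')$ with all its points in $(\C^*)^n$.
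\end{proposition}

\proof We may discard the rows which lie in no window. Let $Z_i\subset\Lambda_i\subset R^B$ be the hypersurface and the linear space given by the $i$-th wall.

\medskip
\noindent$\bullet$ \emph{Choice of the weights.} Put $w_k=\|k\|^2+\eps\lambda^k$ and $\eps_i=\eps\lambda^{s_i}$. For $\eps$ small enough, there are points $z_i$ such that $Z_i$ is a component of the set $Z(z_i,\eps_i)$ attached to $\Sigma_i$. With $u_i=-2(s_i+z_i)$, the numbers
$$v^i_k=w_{s_i+k}+u_i\cdot k$$
differ from $v_k(z_i,\eps_i)$ by a constant independent of $k$. Write $Q_i=Q_{z_i}$. By (\ref{far}),
\begin{equation}\label{far2}
v^i_k>v^i_h\quad\text{for }h\in Q_i,\ k\notin B.
\end{equation}
Only finitely many rows are involved. The signs in (G1) and the inequalities (\ref{far2}) are homogeneous linear conditions on $(w,u_1,\ldots,u_r)$ with integer coefficients. We may therefore replace $w$ and the $u_i$ by integral vectors satisfying the same conditions. Let $Z_i^\circ\subset Z_i$ be a dense open set on which lemma \ref{branch} holds for $v^i$ and formula (\ref{log}) is valid.

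\medskip
\noindent$\bullet$ \emph{The limit problem.} Choose distinct $x_1,\ldots,x_r\in\C^*$. For $\eta_i\in(\C^*)^\ell$, define a linear map
$$\Psi_i:\bigoplus V_k\fl R^B,\qquad\Psi_i(a)=\bigl(\eta_i^k\,a_{s_i+k}(x_i+x)\bigr)_{k\in B}.$$
By (P1) and Hermite interpolation, the induced map
\begin{equation}\label{hermite}
\bigoplus V'_k\fl\bigoplus_iR^B/\Lambda_i
\end{equation}
is surjective. The elements $a$ such that $\Psi_i(a)\in\Lambda_i$ for all $i$ are given by
$$a_k=x^{o_k}\prod_i(x-x_i)^{m^i_k}\,b_k(x),\qquad\deg b_k<\beta_k:=\al(k)-\sum_im^i_k,$$
where $x^{o_k}$ is the first monomial of $V_k$. As $\beta_k\geq K$, each $\Psi_i$ maps this space onto $\Lambda_i$. As $\bar e\neq0$ for a wall, the images of $Z_i^\circ$ under the scalings $(a_k)\mapsto(\eta^{-k}a_k)$ cover a dense open subset of $\Lambda_i$. So, for general $b=(b_k)$, the $\eta_i$ can be chosen in such a way that $\Psi_i(a)\in Z_i^\circ$ for all $i$.

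We claim that $(\Psi_i)_i$ is then transversal to $\prod Z_i$ at $a$. By (\ref{hermite}) and (\ref{log}), this amounts to the independence of the $r$ linear forms
$$b'\longmapsto\sum_ke^i_k\,\frac{b'_k(x_i)}{b_k(x_i)}\qquad(\deg b'_k<\beta_k).$$
Multiply the $i$-th form by the product of the $b_k(x_i)$, for $k$ in the support of $e^i$. The forms now depend polynomially on $b$, so it is enough to test one value. Take
$$b_k=\prod_{i:\,k_i=k}(x-x_i),$$
which is allowed by (P2). For a marked index, the form becomes a nonzero multiple of $b'_{k_i}(x_i)$. These forms are independent by (P2), and they vanish on the subspace $\{b'_k=\theta_kb_k,\ \theta_k\in\C\}$. On that subspace, the form of an unmarked index is a nonzero multiple of $e^i\cdot\theta$. These are independent by (P3), and the claim follows.

\medskip
\noindent$\bullet$ \emph{Deformation.} For $t\neq0$ consider
$$f_a=\sum_kt^{w_k}a_k(x)y^k\in V,\qquad P_i=(x_i,t^{u_i}\eta_i).$$
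Substitute $x_i+x$ for $x$ and $t^{u_i}\eta_iy$ for $y$. Up to a unit, $f_a$ becomes
$$\sum_kt^{v^i_k}\eta_i^k\,a_{s_i+k}(x_i+x)\,y^k.$$
Using a linear section of $j_{Q_i}$, rewrite the jets of the terms with $k\notin B$ by means of the rows in $Q_i$. By (\ref{far2}), the jet of the sum then takes the form
$$j_B\Bigl(\bigl(t^{v^i_k}(\Psi_i^ta)_k\bigr)_{k\in B}\Bigr),$$
where the linear map $\Psi_i^t$ is polynomial in $t$ and $\Psi_i^0=\Psi_i$. Thus $f_a$ satisfies $\Sigma_i$ at $P_i$ if and only if $\Psi_i^ta\in(\Sigma_i)_B(t)$.

Apply lemma \ref{branch} with a common exponent $\gamma$, and then the implicit function theorem. For small $t=s^\gamma\neq0$, we get elements $a(s)$, tending to $a$, which satisfy these $r$ conditions. The tangent space $W_i(s)$ to $(\Sigma_i)_B(t)$ at $\Psi_i^ta(s)$ tends to the tangent space to $Z_i$. So transversality persists, and this is the first surjectivity required of a solution.

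For the second one, choose for the $i$-th wall an index $h$ with $\bar e_h\neq0$. The inverse image of $I^+_{P_i}(f_{a(s)})$ in $R^B$ contains $W_i(s)+\C\,\vartheta_h\Psi_i^ta(s)$. By (\ref{log}) this space tends to $\Lambda_i$. The second surjectivity therefore follows from that of (\ref{hermite}). \sq

\section{Filling the rows}

Let $N\geq2$ be a multiple of all the nonzero determinants of $\ell$ vectors taken from $B-B$. Fix a positive multiple $\nu$ of $N$, and two integers $b$ and $l_0$. For a large integer $q$, put
\begin{equation}\label{A}
A=\{(i,j)\in\N\times\N^\ell:\ |j|\leq q-l_0,\ \ i<\nu(q-|j|)+b\}.
\end{equation}
Its cardinality has order $q^n$. In the coordinates $x=\xi/(y_1\cdots y_\ell)$ and $y$, the monomial $\xi^iy^j$ becomes $x^iy^k$, with $k=j+(i,\ldots,i)$. Set $p=\nu\ell-1$. The row $k$ of $A$ consists of the integers $i$ such that
$$0\leq i\leq\min_hk_h,\qquad\ell i\geq|k|-q+l_0,\qquad pi>\nu(|k|-q)-b.$$
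Let $\al(k)$ be their number. This direction for the rows has two advantages: $\al$ has no jump at the boundary of its support, and $p$ is prime to $N$.

In this section, ``bounded'' and $O(\cdot)$ refer to constants depending only on $n,K,\kappa,\nu,b,l_0$. The support of $\al$ lies in a ball of radius $O(q)$, and the values of $\al$ at neighbouring points differ by $O(1)$. Consider the hyperplanes
\begin{equation}\label{hyp}
k_h=0,\qquad k_h=k_{h'}\ \ (h\neq h'),\qquad|k|=q,\qquad pk_h=\nu(|k|-q).
\end{equation}
Since $\nu/p>1/\ell$, the second inequality defining a row matters only when $|k|-q$ is bounded. So, outside a bounded neighbourhood of these hyperplanes, one of two things happens in each chamber. Either $\al$ vanishes, or it is the sum of an affine function and a bounded $p\Z^\ell$-periodic function. In the second case, $\al$ tends to infinity with the distance to the hyperplanes, uniformly in $q$. Finally, a bounded neighbourhood of the hyperplanes has $O(q^{n-2})$ lattice points in a ball of radius $O(q)$.

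\begin{proposition}\label{fill}
There is a constant $C_0$ such that any local conditions $\Sigma_1,\ldots,\Sigma_r$ of order $K$ with $\sum c(\Sigma_i)\leq\#A-C_0q^{n-2}$ admit a placement.
\end{proposition}

\proof By enlarging $C_0$ we may assume that $q$ is large. Choose for each $\Sigma_i$ the $\ell$ walls of proposition \ref{walls}. Call \emph{profile} the list of their vectors $m$ and of the supports of their vectors $e$. The number of possible profiles is bounded. For a profile $\pi$ which occurs, let $r_\pi$ be the number of its occurrences and $c_\pi$ its codimension.

The vector $\bar e$ is a linear combination of differences of elements of the support of $e$. By multilinearity of the determinant, we can therefore choose $k'_h$ and $k''_h$ in the $h$-th support of a profile in such a way that the $\ell$ vectors $k''_h-k'_h$ are independent.

We shall construct \emph{slots}. A slot consists of a profile, one of its $\ell$ walls, a level, and possibly a mark. It is enough to obtain at least $r_\pi$ slots of each profile $\pi$, satisfying (P1), (P2) and (P3).

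Let $C_1$ be a constant, to be fixed at the end; none of the estimates below depends on it. If $C_0$ is large compared with $C_1$, there are real numbers $r'_\pi\geq r_\pi+C_1q^{n-2}$ with $\sum c_\pi r'_\pi=\#A$. Let $\pi_0$ be a profile for which $r'_\pi$ is largest. Write $c_0$ for its codimension, and $g_h=k''_h-k'_h$ for its $\ell$ vectors.

\medskip
\noindent$\bullet$ \emph{Unmarked slots.} Put $S=\{k:\al(k)>c_0\}$ and $\al'=\max(\al-c_0,0)$. At each level in $S$ we put one unmarked slot, using the first wall of $\pi_0$. The supports of the corresponding vectors $e^i$ have distinct lexicographically first elements, so (P3) holds. Far from the hyperplanes, these slots contribute $c_0-1$ to the load of each row of $S$.

Define $\theta_\pi$ by
$$\theta_{\pi_0}=\frac{r'_{\pi_0}-\#S}{\#A-c_0\#S},\qquad\theta_\pi=\frac{r'_\pi}{\#A-c_0\#S}\quad(\pi\neq\pi_0).$$
Then $\sum c_\pi\theta_\pi=1$. Since $\#S=O(q^{n-1})$, the number $\theta_{\pi_0}$ is bounded below by a positive constant. Note also that
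\begin{equation}\label{total}
\sum_k\al'(k)=\#A-c_0\#S+O(q^{n-2}).
\end{equation}

\medskip
\noindent$\bullet$ \emph{Marked slots, first approximation.} Each profile $\pi$ gives $2\ell$ \emph{species} of marked slots: the $h$-th wall, marked at $k'_h$ or at $k''_h$. A slot of species $\sigma$ and level $s$ contributes $\varphi_\sigma(k-s)$ to the load of the row $k$, where $\varphi_\sigma$ is a nonnegative function of total mass $c_\pi$. Fix a finitely supported probability measure $\psi_\sigma$ on $\Z^\ell$ whose barycentre is opposite to that of $\varphi_\sigma$. Consider the real numbers
$$n^*_\sigma(s)=\frac{\theta_\pi}{2\ell}\,(\psi_\sigma*\al')(s).$$
If we could use $n_\sigma^*(s)$ slots of species $\sigma$ at each level $s$, their total load would be $\Pi*\al'$, where $\Pi$ is a probability measure with bounded support and barycentre $0$. Convolution with $\Pi$ fixes affine functions. So $\al'-\Pi*\al'$ is bounded and, in each chamber, far from the hyperplanes, it is $p\Z^\ell$-periodic with mean zero.

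Write $\nabla_hF(k)=F(k)-F(k-g_h)$. The determinant of the $g_h$ divides $N$, so they generate $(\Z/p\Z)^\ell$. Hence a bounded periodic function with mean zero can be written $\sum_h\nabla_hF_h$, with bounded periodic $F_h$.

We now round off. Put $U_\sigma(s)=\sum_{j\geq0}n^*_\sigma(s-jg_1)$, and use
$$n_\sigma(s)=\lfloor U_\sigma(s)\rfloor-\lfloor U_\sigma(s-g_1)\rfloor\geq0$$
slots of species $\sigma$ at the level $s$. The difference $n^*_\sigma-n_\sigma$ is $\nabla_1$ of the fractional part of $U_\sigma$. Its sum along a line $s+\Z g_1$ lies in $[0,1)$, and only $O(q^{n-2})$ such lines meet its support. By (\ref{total}), the number of slots of profile $\pi$, marked or not, is thus $r'_\pi+O(q^{n-2})$.

Let $G$ be $\al'$ minus the load of the marked slots. It is bounded and integer valued. Let $\Omega$ be the set of rows of $S$ at distance at least $\rho_1$ from the hyperplanes (\ref{hyp}), where $\rho_1$ is a large constant. We have shown that
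\begin{equation}\label{flow}
G=\sum_h\nabla_hF_h\quad\text{on }\Omega,
\end{equation}
for real functions $F_h$ which are bounded independently of $\rho_1$.

\medskip
\noindent$\bullet$ \emph{Exact adjustment.} The matrix of the linear system (\ref{flow}) is a submatrix of the incidence matrix of a directed graph, so it is totally unimodular. Since $G$ is integral, each value of each $F_h$ can be rounded up or down so that (\ref{flow}) still holds. Set the values which do not occur in (\ref{flow}) equal to zero, and let $C_2$ bound all the absolute values.

Take a slot of profile $\pi_0$, with the $h$-th wall, at the level $k-k'_h$. Changing its mark moves one unit of load between the rows $k$ and $k+g_h$. Since $\theta_{\pi_0}$ is bounded below, we can choose $\rho_1$ so large that every species of $\pi_0$ has at least $C_2+\kappa$ slots at each level whose window meets $\Omega$. We may then move $F_h(k)$ units from $k+g_h$ to $k$, for all $h$ and $k$; a negative number means a move in the opposite direction.

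By (\ref{flow}), the marked slots now have load exactly $\al'$ on $\Omega$. With the unmarked ones, the load on $\Omega$ is $\al'+c_0-1=\al-1$, which is (P2). Each row of $\Omega$ still carries at least $\kappa$ marks, so (P1) holds there too.

\medskip
\noindent$\bullet$ \emph{The remaining rows.} A row outside $\Omega$ which lies in some window is at bounded distance from the hyperplanes. There are $O(q^{n-2})$ such rows, and each has load at most $\al(k)+O(1)$. If $\al(k)\geq\kappa$, we delete $O(1)$ slots to bring the load down to at most $\al(k)-\kappa$. If $\al(k)<\kappa$, then $\al$ is bounded near $k$, so only $O(1)$ slots have $k$ in their window; we delete them all.

The three properties now hold everywhere, and there remain $r'_\pi+O(q^{n-2})$ slots of profile $\pi$. For $C_1$ large enough, this is at least $r_\pi$. \sq

\section{Proof of Theorem 1}

By the examples of section 1, theorem \ref{main} is a special case of the following statement.

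\begin{theorem}\label{general}
Given $X$, $L$ and $K$, there is a constant $C$ with the following property. Let $\Sigma_1,\ldots,\Sigma_r$ $(r\geq1)$ be local conditions of order $K$ such that
$$\sum c(\Sigma_i)\leq\dim|dL|-Cd^{\,n-2},$$
and let $(P_1,\ldots,P_r)$ be general in $X^r$. Then there is a section $f\in H^0(X,dL)$ satisfying $\Sigma_i$ at $P_i$ for all $i$, whose divisor is irreducible and smooth away from the $P_i$, and for which $H^0(X,dL)\to\bigoplus\OO_{P_i}/I_{P_i}(f)$ is surjective.
\end{theorem}

\proof By enlarging $C$ we may assume that $d$ is large. Choose a multiple $h$ of $N$ such that $H=hL$ is very ample, and put $\nu=H^n$. Choose $\kappa\geq K$ such that $\omega_X(\kappa H)$ is globally generated. Write $dL=M+qH$, where $M$ is one of the divisors $0,L,\ldots,(h-1)L$.

\medskip
\noindent$\bullet$ \emph{Degeneration to monomials.} Let $y_1,\ldots,y_\ell$ be sections of $H$ which cut out transversally a smooth irreducible curve $\Gamma$. There are integers $l_0$ and $b$, depending only on $M$, such that for $l\geq l_0$ the restriction
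$$H^0(X,M+lH)\fl H^0(\Gamma,M+lH)$$
is onto a space of dimension $\nu l+b$. Define $A$ by (\ref{A}). As functions of $q$, both $\#A$ and $\chi(X,M+qH)$ have $\ell$-th backward difference $\nu q+b$ for large $q$. Hence
$$\#A=h^0(X,dL)+O(q^{n-2}).$$

Let $o$ be a general point of $\Gamma$. For $l_0\leq l\leq q$, the sections of $M+lH$ on $\Gamma$ have vanishing orders $0,1,\ldots,\nu l+b-1$ at $o$. Trivialize $M$ and $H$ near $o$, and complete $y$ to local coordinates $(\xi,y)$ centred at $o$. For each $(i,j)\in A$, multiplying a suitable section of $M+(q-|j|)H$ by $y^j$, we obtain a section of $dL$ of the form
$$f_{ij}=y^j\bigl(\xi^i+O(\xi^{i+1})+O(y)\bigr).$$
If $\gamma$ exceeds all the exponents $i$, then $t^{-i-\gamma|j|}f_{ij}(t\xi,t^\gamma y)$ tends to $\xi^iy^j$ as $t\to0$, uniformly on compact sets.

Let $V$ be the span of these monomials, and $V'$ the span of those with $j_1\geq\kappa$. In each row, $V'$ omits at most the last $\kappa$ monomials. For $C$ large, propositions \ref{fill} and \ref{glue} give a solution in $(V,V')$, at points where $y_1\neq0$. It survives for small $t\neq0$. The sections $f_{ij}$ with $j_1\geq\kappa$ are divisible by $y_1^\kappa$ on $X$. We have thus found $f\in H^0(X,dL)$ and distinct points $P_i$, at which $f$ satisfies the $\Sigma_i$, such that the maps
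\begin{equation}\label{two}
H^0(X,dL)\to\bigoplus\OO_{P_i}/I_{P_i}(f),\qquad H^0(X,dL-\kappa H)\to\bigoplus\OO_{P_i}/I^+_{P_i}(f)
\end{equation}
are surjective.

\medskip
\noindent$\bullet$ \emph{General position.} The tuples $(f,P_1,\ldots,P_r)$ with these properties form a locally closed subvariety of $H^0(X,dL)\times X^r$. Let $\FF$ be one of its irreducible components. By the first surjectivity, $\FF$ is smooth over $X^r$. So every dense open subset of $\FF$ dominates $X^r$, and it is enough to study a general member of $\FF$.

\medskip
\noindent$\bullet$ \emph{Smoothness.} Let $Y\subset X$ be the finite scheme defined by the ideals $I^+_{P_i}(f)$. A vector $(\dot f,\dot P_1,\ldots,\dot P_r)$ is tangent to $\FF$ if and only if, in local coordinates, $\dot f+\partial_{\dot P_i}f\in I_{P_i}(f)$ for all $i$. The sections $\dot f$ which occur are therefore exactly those of $\II_Y(dL)$.

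As in section 4 of \cite{Mi}, we use Castelnuovo--Mumford regularity. By (\ref{two}), the scheme $Y$ imposes independent conditions on $dL-\kappa H$, hence on $dL-H$. Together with Serre vanishing on $X$, this gives $H^i(\II_Y(dL-iH))=0$ for all $i\geq1$. So $\II_Y(dL)$ is globally generated.

It follows that the universal divisor in $\FF\times X$ is smooth away from the $r$ marked sections. By generic smoothness, the divisor $D$ of a general member of $\FF$ is smooth away from the $P_i$.

\medskip
\noindent$\bullet$ \emph{Irreducibility.} The divisor $D$ is reduced, and it is connected since it is ample. If $n\geq3$, it is normal by Serre's criterion, hence irreducible.

Let $n=2$, and suppose that the general $D$ is reducible. Near a general point of $\FF$, after an \'etale base change, the universal curve splits as a sum $D_1+D_2$ of two families of curves. Differentiating a local factorization $f=f_1f_2$, we see that every $\dot f$ vanishes on the finite scheme $Y'=D_1\cap D_2$. Since $\II_Y(dL)$ is globally generated, $Y'\subset Y$.

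By (\ref{two}) and the choice of $\kappa$, the scheme $Y'$ then imposes independent conditions on $\omega_X(D)$. With Kodaira vanishing, this gives $H^1(\II_{Y'}\otimes\omega_X(D))=0$. On the other hand, consider the Koszul sequence
$$0\fl\omega_X\fl\omega_X(D_1)\oplus\omega_X(D_2)\fl\II_{Y'}\otimes\omega_X(D)\fl0.$$
The middle term has no $H^2$, by Serre duality. So $H^1(\II_{Y'}\otimes\omega_X(D))$ maps onto $H^2(\omega_X)=\C$. This contradiction ends the proof. \sq

\end{document}
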